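\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\oh}{\mathrm{oh}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\cstar}{\textrm{C}$^*$}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{The embedding problem for near inclusions of C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

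\section{Introduction}

We show that a near inclusion
\[ A \subseteq_\gamma B \]
of separable \cstar-algebras need not give an embedding of $A$ in $B$,
however small $\gamma$ is, and we find all the exact algebras $B$ for which
it always does. They are the algebras of type~I. Every other \cstar-algebra,
the CAR algebra for instance, nearly contains a separable \cstar-algebra
that is not exact (Theorems~\ref{thm:nonexact} and~\ref{thm:main}).
We also consider the problem with $A$ fixed. For a countable exact group $G$,
all sufficiently small near inclusions of $C^*_r(G)$ give embeddings if and
only if $G$ is amenable (Corollary~\ref{cor:groups}).

For \cstar-algebras on a common Hilbert space, $A\subseteq_\gamma B$ means that
\[ \dist(a,B)\le \gamma\|a\| \qquad (a\in A). \]
The near inclusion is \textsl{complete} if $M_m(A)\subseteq_\gamma M_m(B)$
for all $m$. Two algebras are \textsl{completely $\gamma$-close} if this holds
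in both directions. An \textsl{embedding} is an injective $*$-homomorphism.
It is not required to be unital, spatial or close to the identity map.

Near inclusions were introduced by Christensen~\cite{Chr80} as the one-sided
form of the perturbation theory of Kadison and Kastler~\cite{KK}.
The embedding problem is stated in the introduction of~\cite{CSSWW}.
Johnson~\cite{Joh94} obtained embeddings when $B$ is separable and
subhomogeneous. Christensen, Sinclair, Smith, White and Winter~\cite{CSSWW}
did so when $A$ is separable and both algebras are nuclear, among other cases.
Hirshberg, Kirchberg and White~\cite{HKW} then removed the hypothesis on $B$:
\begin{quote}
(HKW)\quad There is a constant $\gamma_0>0$ such that $A$ embeds in $B$
whenever $A$ is separable and nuclear and $A\subseteq_{\gamma_0}B$.
\end{quote}
Recent preprints of OpenAI prove that close von Neumann algebras are conjugate
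by a unitary near the identity~\cite{OAI1}, and that close separable
\cstar-algebras need not be unitarily conjugate~\cite{OAI3}. The negative result
closest to ours is~\cite{OAI2}, which gives near inclusions of von Neumann algebras
that cannot be corrected by unitaries near the identity. In those examples
embeddings do exist. Our examples are \cstar-algebras, and we do not settle
the existence of embeddings for von Neumann algebras.

Nuclearity passes to sufficiently close algebras~\cite{Chr80}. The
corresponding question for exactness was raised in~\cite{CSSW}; see also
\cite{PTWW}. Theorem~\ref{thm:nonexact} answers it in the negative, even for
completely close algebras.

The cycle algebras of Section~2 are modelled on the work of Donsig and Power~\cite{DP} on
$2n$-cycle algebras. They show that, for $n\ge3$, the shape of the cycle forces
the maps in a factorisation to be rigid, that is, to be built from symmetries of the
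cycle. An alternating sum of multiplicities then detects what $K_0$ does not.
We apply this idea to \cstar-algebras assembled along a $2n$-cycle, with one of
two close homomorphisms placed on each edge. Every embedding between these
algebras is rigid, and it gives an approximate factorisation of each edge map
through the corresponding edge map of the target. One of the two
homomorphisms factors through a nuclear algebra and the other does not, and so
an alternating sum obstructs embeddings. The later sections use the same
obstruction for a single edge. We borrow the method of~\cite{DP} for Theorem~\ref{thm:cycles}, but do not
need its theorems.

The two homomorphisms come from perturbing a semicircular system at the vacuum
vector. This was suggested by the deformation of the regular representation of a
free group due to Pytlik and Szwarc~\cite{PS}, whose uniform continuity is
exploited in~\cite{BOT}. The commutation relation in the proof is that of
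Voiculescu's dual system~\cite{Voi}. Making algebras close by perturbing them
modulo a common ideal goes back to Choi and Christensen~\cite{CC}. Our test for
exactness is Wassermann's~\cite{Was}, applied to the matrices of Haagerup and
Thorbj{\o}rnsen~\cite{HT}. The main theorem may be compared with Blackadar's
theorem~\cite{Bla} that every \cstar-algebra not of type~I has a nonnuclear
subalgebra.

\textbf{Organisation}.
Section~2 constructs the two homomorphisms and the cycle algebras, and produces
close exact algebras none of which embeds in another. Section~3 treats near
inclusions of a given algebra $A$. Section~4 treats near inclusions in a given
algebra $B$, proves the main theorem, and ends with an explicit example.

\section{Cycles of semicircular systems}

Unadorned tensor products of \cstar-algebras are minimal, and $\overline{x}$
denotes $x$ regarded as an element of the conjugate algebra. For a finite
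tuple $x=(x_i)$ in a \cstar-algebra put
\[ \|x\|_{\oh}=\Big\|\sum_i x_i\otimes\overline{x_i}\Big\|^{1/2}. \]
This quantity does not increase under $*$-homomorphisms. We shall use
\begin{equation}\label{eq:cs}
\Big\|\sum_i y_i\otimes x_i\Big\|\le\|y\|_{\oh}\|x\|_{\oh},
\qquad
\|y\|_{\oh}^2\le\Big\|\sum_i y_iy_i^*\Big\|^{1/2}\Big\|\sum_i y_i^*y_i\Big\|^{1/2}.
\end{equation}
The first is Haagerup's Cauchy--Schwarz inequality~\cite{Haa}. The second
follows on writing $\sum y_i\otimes\overline{y_i}$ as a row times a column.

For $k\ge2$, let $\sF$ be the full Fock space over $\bC^k$. It has an
orthonormal basis $(\delta_u)$ indexed by the words in $1,\dots,k$. Write
$\Omega$ for the vector of the empty word and $P$ for the projection onto
$\bC\Omega$. The left and right creation operators are given by
$\ell_i\delta_u=\delta_{iu}$ and $\ell_i'\delta_u=\delta_{ui}$. Put
\[ s_i=\ell_i+\ell_i^*,\qquad \sS=C^*(1,s_1,\dots,s_k),\qquad
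\sT=C^*(\ell_1,\dots,\ell_k). \]
The Cuntz--Toeplitz algebra $\sT$ is nuclear and contains $\sS$ and $P$.
The vector $\Omega$ gives a faithful tracial state on $\sS$ for which the $s_i$
are free and semicircular. Hence $\sS$ embeds unitally in $C^*_r(\bF_k)$, and
$\sS''\cong L(\bF_k)$~\cite{VDN}. In particular, the only projections in $\sS$
are $0$ and $1$~\cite{PV}. Since the $\ell_i$ are isometries with orthogonal
ranges, selfadjoint operators $b_1,\dots,b_k$ satisfy
\begin{equation}\label{eq:two}
\Big\|\sum_i s_i\otimes b_i\Big\|\le 2\Big\|\sum_i b_i^2\Big\|^{1/2}.
\end{equation}

\begin{lma}\label{lma:deform}
Let $x=(x_1,\dots,x_k)$ be a tuple of selfadjoint elements of a unital
\cstar-algebra $D$, with $\|x\|_{\oh}\le1/2$. There is a unital $*$-homomorphism
$\rho_x:\sS\to\sT\otimes D$ such that
\[ \rho_x(s_i)=s_i\otimes1+P\otimes x_i, \]
and $\|\rho_x-\rho_0\|_{\cb}\le4\|x\|_{\oh}$, where $\rho_0(f)=f\otimes1$.
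\end{lma}

\begin{proof}
Let $f$ be a polynomial in $k$ noncommuting selfadjoint variables, with
coefficients in $M_m$. Multiplying out each monomial gives, for arbitrary
operators $y_1,\dots,y_k$, a finite expansion
\[ f(s\otimes1+P\otimes y)=\sum_u H_u(f)\otimes y_u. \]
Here $y_u=y_{i_1}\cdots y_{i_d}$ for $u=i_1\cdots i_d$, and
$H_u(f)\in M_m(\sT)$ does not depend on $y$. The empty word contributes
$f(s)\otimes1$. Also $H_u(f)^*=H_{\tilde u}(f^*)$, where $\tilde u$ is $u$
reversed.

Take isometries $v_1,\dots,v_k$ with orthogonal ranges and put
$R=\sum_j(\ell_j')^*\otimes v_j$. Then $RR^*=1\otimes\sum v_jv_j^*\le1$.
From $[(\ell_j')^*,s_i]=\delta_{ij}P$ and $(\ell_j')^*P=0$ we obtain
\[ (1-tR)(s_i\otimes1+tP\otimes v_i)=(s_i\otimes1)(1-tR). \]
Thus, for $|t|<1$ and with $R$ amplified to matrices,
\[ f(s\otimes1+tP\otimes v)=(1-tR)^{-1}(f(s)\otimes1)(1-tR). \]
Comparing the coefficients of $t^d$, for $d\ge1$, gives
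\[ \sum_{|u|=d}H_u(f)\otimes v_u=R^{d-1}[R,f(s)\otimes1]. \]
The $v_u$ with $|u|=d$ are isometries with orthogonal ranges, so
\[ \Big\|\sum_{|u|=d}H_u(f)^*H_u(f)\Big\|^{1/2}\le2\|f(s)\|. \]
Applying this to $f^*$ gives the same bound with $H_u(f)H_u(f)^*$ in place of
$H_u(f)^*H_u(f)$.

Now $\sum_{|u|=d}x_u\otimes\overline{x_u}=(\sum_i x_i\otimes\overline{x_i})^d$.
By~\eqref{eq:cs}, therefore,
\[ \|f(s\otimes1+P\otimes x)-f(s)\otimes1\|
\le\sum_{d\ge1}2\|f(s)\|\,\|x\|_{\oh}^d\le4\|x\|_{\oh}\|f(s)\|. \]
It follows that $f(s)\mapsto f(s\otimes1+P\otimes x)$ is a well-defined bounded
$*$-homomorphism on a dense subalgebra of $\sS$. Its extension has the stated
properties.
\end{proof}

The lemma is useful because $\|x\|_{\oh}$ may be small while $\sum x_i^2$ is not.

\begin{defn}
A tuple $a=(a_1,\dots,a_k)$ of selfadjoint elements of a unital
\cstar-algebra is \textsl{$\epsilon$-thin} if $\sum a_i^2=1$ and
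$\|a\|_{\oh}\le\epsilon$.
\end{defn}

A tracial state on a unital algebra $A\subseteq\sB(H)$ is \textsl{amenable}
if it extends to a state of $\sB(H)$ that is invariant under conjugation by the
unitaries of $A$; see \cite[Chapter~6]{BO}. The next lemma is a standard
argument going back to Connes.

\begin{lma}\label{lma:thin}
A unital \cstar-algebra $A$ with no amenable tracial state has
$\epsilon$-thin tuples for every $\epsilon>0$. If $G$ is a nonamenable group,
then $C^*_r(G)$ has $\epsilon$-thin tuples in the group ring.
\end{lma}

\begin{proof}
Suppose that $\|\sum_{j=1}^m u_j\otimes\overline{u_j}\|=m$ for every finite
family of unitaries of $A$. Taking $u_1=1$, we find Hilbert--Schmidt operators
$\xi$ of norm one with every $\|u_j\xi u_j^*-\xi\|_2$ as small as we wish. The
states $y\mapsto\langle y\xi,\xi\rangle$ then cluster at an invariant state of
$\sB(H)$, contrary to hypothesis. So some family has
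$\|\sum u_j\otimes\overline{u_j}\|<m$. In $C^*_r(G)$ there is such a family in
$G$, by Kesten's criterion and Fell's absorption principle.

Replacing the family by its products of a large fixed length, we may assume that
$\|\sum u_j\otimes\overline{u_j}\|\le\epsilon^2m$. Let $a$ consist of the real
and imaginary parts of the elements $m^{-1/2}u_j$. Then $\sum a_i^2=1$, and
$\sum a_i\otimes\overline{a_i}$ is the real part of
$m^{-1}\sum u_j\otimes\overline{u_j}$.
\end{proof}

If $0<\gamma<1$ and $a$ is $(\gamma/12)$-thin, then
\begin{equation}\label{eq:close}
\|\rho_{3a}-\rho_0\|_{\cb}\le\gamma,
\end{equation}
and in particular $\rho_{3a}$ is injective. The map $\rho_0$ factors through
the nuclear algebra $\sT$. Its neighbour does not, even approximately.

\begin{lma}\label{lma:nofactor}
Let $M$ be a von Neumann algebra with a faithful normal tracial state $\tau$,
and let $a$ be a $(1/6)$-thin tuple in $M$. Then
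$\rho_{3a}:\sS\to\sB(\sF)\overline\otimes M$ is not a pointwise weak$^*$ limit
of compositions $\sS\to\sT\to\sB(\sF)\overline\otimes M$ of completely positive
contractions.
\end{lma}

\begin{proof}
Let $a_i'\in M'$ be right multiplication by $a_i$ on $L^2(M,\tau)$.
Completely positive contractions may be tensored with the identity of $M'$ in both the minimal and
the maximal norm, and these norms agree on $\sT\odot M'$. So any
composition $\Lambda$ of the stated kind satisfies
\[ \Big\|\sum_i\Lambda(s_i)(1\otimes a_i')\Big\|
\le\Big\|\sum_i s_i\otimes a_i'\Big\|\le2, \]
by~\eqref{eq:two}. This bound passes to pointwise weak$^*$ limits. But the vector
state of $\Omega\otimes\hat1$ takes the value $3\tau(\sum a_i^2)=3$ on
$\sum\rho_{3a}(s_i)(1\otimes a_i')$.
\end{proof}

\subsection{Rigid Embeddings}

Let $D=C^*_r(\bF_2)$ and $M=L(\bF_2)$. The algebra $D$ is exact and simple,
and it has a unique tracial state $\tau$~\cite{BO,Pow}. Fix $0<\gamma<1$ and a
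$(\gamma/12)$-thin tuple $a$ in $D$. Put $\rho^0=\rho_0$ and
$\rho^1=\rho_{3a}$.

The \textsl{$2n$-cycle} has vertex set $\bZ/2n\bZ$, and its $i$-th edge joins
$i$ to $i+1$. The edges are directed from the even vertices, or \textsl{sources},
to the odd vertices, or \textsl{ranges}. For each edge $e$ let
$H_e=\ell^2\otimes\sF$, and let $V_{e,l}:\sF\to H_e$ be the isometry onto the
$l$-th copy of $\sF$. We also write $V_{e,l}$ for $V_{e,l}\otimes1$.
Put $H=\bigoplus_eH_e$. For a vertex $u$, let $H_u$ be the
sum of the two spaces $H_e$ with $e$ incident to $u$, and let
$p_u\in\sB(H)\otimes D$ be the corresponding projection.

\begin{defn}
A \textsl{signature} is a tuple $r=(r_1,\dots,r_{2n})\in\{0,1\}^{2n}$, indexed
by the edges. For a range $w$, a source $v$ and $f\in\sS$, put
\[ J_w=\sK(H_w)\otimes D,\qquad
\phi^r_v(f)=\bigoplus_{e\ni v}1_{\ell^2}\otimes\rho^{r_e}(f). \]
With $J=\bigoplus_wJ_w$, the \textsl{cycle algebra} of signature $r$ is
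\[ A(r)=J+\sum_v\phi^r_v(\sS)\subseteq\sB(H)\otimes D. \]
\end{defn}

This is a separable unital \cstar-algebra in which each $J_w$ is an ideal. It
contains $p_v=\phi^r_v(1)$ for each source $v$, and it commutes with $p_w$ for
each range $w$. It is exact, since it lies in the tensor product of $D$ with
the nuclear algebra $\sK(H)+\bigoplus_e1\otimes\sT$.

Compressing by $V_{e,l}$ and letting $l\to\infty$ shows that
\[ \Big\|z+\sum_v\phi^r_v(f_v)\Big\|\ge\max_v\|f_v\|
\qquad(z\in M_m(J),\ f_v\in M_m(\sS)). \]
Hence $A(r)/J$ is the direct sum $\sS^n$ of $n$ copies of $\sS$. Changing $r$
while keeping $z$ and the $f_v$ fixed, we see from~\eqref{eq:close} that any two
of the algebras $A(r)$ are completely $\gamma$-close.

The next two lemmas play the part of the rigidity lemma
\cite[Lemma~2.3]{DP}.

\begin{lma}\label{lma:rigid}
Let $n\ge3$ and let $\theta:A(r)\to A(r')$ be an embedding. There is an
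automorphism $\sigma$ of the directed $2n$-cycle such that
\[ \theta(J_w)\subseteq J_{\sigma(w)},\qquad \theta(p_v)-p_{\sigma(v)}\in J \]
for all ranges $w$ and all sources $v$.
\end{lma}

\begin{proof}
Let $v$ be a source adjacent to the range $w$. Then $p_v$ dominates an infinite
sequence $q_1,q_2,\dots$ of nonzero orthogonal projections that are equivalent
in $J_w$. Since $\sS^n$ has a faithful tracial state, the images of the
$\theta(q_j)$ in $A(r')/J$ vanish. As $J_w$ is simple, $\theta(J_w)\subseteq J$.

Let $w'$ be any range with $p_{w'}\theta(J_w)\ne0$. There is at least one,
since $\theta$ is injective. The projections $p_{w'}\theta(q_j)$ are nonzero,
orthogonal and equivalent. The canonical trace of $J$ is faithful and is finite
on projections, so
\begin{equation}\label{eq:large}
p_{w'}\theta(p_v)\notin J.
\end{equation}
In particular, the images of the $\theta(p_v)$ in $\sS^n$ are $n$ nonzero
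orthogonal projections. Since $\sS$ has no nontrivial projections, there is a
permutation $\sigma$ of the sources with $\theta(p_v)-p_{\sigma(v)}\in J$.

Now \eqref{eq:large} gives $p_{w'}p_{\sigma(v)}\ne0$. Thus $w'$ is adjacent to
$\sigma(v)$ for both neighbours $v$ of $w$. Because $n\ge3$, two distinct sources
have at most one common neighbour. So $w'$ is unique, and we call it
$\sigma(w)$. Distinct ranges have distinct pairs of neighbours, so $\sigma$
permutes the ranges. It is the required automorphism.
\end{proof}

\begin{lma}\label{lma:edges}
In the situation of Lemma~\ref{lma:rigid}, $r_e\le r'_{\sigma(e)}$ for every
edge $e$.
\end{lma}

\begin{proof}
Let $e$ join the source $v$ to the range $w$, and put $w'=\sigma(w)$. Write
$\sM_w=\sB(H_w)\overline\otimes M$, with its canonical trace $\Tr$, and similarly
for $w'$. We first construct a left inverse for $\theta$ at $w$.

Let $(e_{ij})$ be matrix units for $\sK(H_w)$. Put
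$f_{ij}=\theta(e_{ij}\otimes1)\in J_{w'}$ and $c=\Tr(f_{11})$, so that
$0<c<\infty$. The von Neumann algebra $N=f_{11}\sM_{w'}f_{11}$ has the faithful
normal tracial state $c^{-1}\Tr$. Since $\tau$ is the only tracial state of $D$,
the map $d\mapsto\theta(e_{11}\otimes d)$ extends to a normal trace-preserving
embedding of $M$ in $N$. The conditional expectation onto its image gives a
normal, unital, completely positive and trace-preserving left inverse$\mathbb E:N\to M$. Define a completely positive contraction
\[ \Psi:\sM_{w'}\to\sM_w,\qquad \Psi(y)=\big[\mathbb E(f_{1i}yf_{j1})\big]_{i,j}. \]
Then $\Tr\Psi(y)\le c^{-1}\Tr(y)$ for $y\ge0$. If $b\in A(r)$ and $p_wb$ has
matrix $[b_{ij}]$, then $f_{1i}\theta(b)f_{j1}=\theta(e_{11}\otimes b_{ij})$.
Hence
\[ \Psi(p_{w'}\theta(b))=p_wb. \]

By Lemma~\ref{lma:rigid} there is a $*$-homomorphism $\alpha:\sS\to\sS$ with
\[ \theta(\phi^r_v(f))=\phi^{r'}_{\sigma(v)}(\alpha(f))+z(f),\qquad z(f)\in J. \]
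So, for every $l$,
\[ \rho^{r_e}(f)=V_{e,l}^*\Psi\big(1\otimes\rho^{r'_{\sigma(e)}}(\alpha(f))\big)V_{e,l}
+V_{e,l}^*\Psi(p_{w'}z(f))V_{e,l}, \]
where the first argument of $\Psi$ is supported on $H_{\sigma(e)}$.

If $y\in J_{w'}$ is positive and has finite trace, then
$\sum_l\Tr(V_{e,l}^*\Psi(y)V_{e,l})<\infty$. The bounded sequence
$V_{e,l}^*\Psi(y)V_{e,l}$ therefore tends to zero in the weak$^*$ topology. Such
elements $y$ span a dense subspace of $J_{w'}$, so the second term above tends
weak$^*$ to zero. If $r'_{\sigma(e)}=0$, then the first term, as a function
of $f$, factors through $\sT$ by completely positive contractions.
Lemma~\ref{lma:nofactor} then forces $r_e=0$.
\end{proof}

Following~\cite{DP}, attach to a signature the integer
\[ h(r)=r_1-r_2+r_3-\dots-r_{2n}. \]
The rotations of the directed cycle preserve the parity of the edge labels, and
the reflections reverse it. Thus an automorphism multiplies $h$ by the sign with
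which it acts on the first homology group of the cycle.

\begin{thm}\label{thm:cycles}
Let $n\ge3$. If $\sum r_i=\sum r_i'$ and $|h(r)|\ne|h(r')|$, then neither of
$A(r)$ and $A(r')$ embeds in the other. Consequently, for every $\gamma>0$,
there are arbitrarily large finite families of separable unital exact
\cstar-algebras, any two of which are completely $\gamma$-close, and none of
which embeds in another.
\end{thm}

\begin{proof}
If $A(r)$ embeds in $A(r')$ and the sums agree, then Lemma~\ref{lma:edges} gives
$r=r'\circ\sigma$, and so $h(r)=\pm h(r')$. For $n$ even, the signatures with
sum $n$ realise each of the values $h=0,2,\dots,n$.
\end{proof}

\section{Lifted Factorisations}

The algebras of Theorem~\ref{thm:cycles} were made for the purpose. We now
start with a given algebra $A$ and place the coefficients of
Lemma~\ref{lma:deform} in its commutant. This produces two close representations
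of $A$, and we build $B$ so that a homomorphism $A\to B$ gives a forbidden
factorisation. Section~4 does not depend on this section.

Let $L=\sO_2*C^*(\bF_\infty)$ be the full unital free product.

\begin{lma}\label{lma:lift}
Let $A$ be exact and let $\beta:A\to L$ be a $*$-homomorphism. Let $q$ be a
representation of $L$ on a space $\sF\otimes K$ whose range commutes with
$\sS\otimes1$. Then, for selfadjoint $a_1,\dots,a_k\in A$,
\[ \Big\|\sum_i q(\beta(a_i))(s_i\otimes1)\Big\|\le2\Big\|\sum_i a_i^2\Big\|^{1/2}. \]
\end{lma}

\begin{proof}
Both free factors of $L$ have the local lifting property, and this property
passes to full free products~\cite{Pis}. By Kirchberg~\cite{Kir93}, the
algebra $\sS''\cong L(\bF_k)$ is a quotient $W/I$ of a \cstar-algebra $W$ with the
weak expectation property, and $L\otimes W=L\otimes_{\max}W$ for any such $W$;
see also \cite[Chapter~13]{BO}.

The commuting representations of $L$ and $W$ therefore give a representation of
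$L\otimes W$. Composing with $\beta\otimes\mathrm{id}$ gives a representation of
$A\otimes W$ that vanishes on $A\otimes I$. Since $A$ is exact, it descends to
$A\otimes\sS''$. Now apply~\eqref{eq:two}.
\end{proof}

\begin{thm}\label{thm:domain}
Let $A$ be a separable unital exact \cstar-algebra that has a faithful tracial
state but no amenable tracial state. For every $\gamma>0$ there is a complete
near inclusion $A\subseteq_\gamma B$, with $B$ separable and unital, such that
the only $*$-homomorphism from $A$ to $B$ is zero.
\end{thm}

\begin{proof}
Assume $\gamma<1$, put $\epsilon=\gamma/24$, and fix an $\epsilon$-thin tuple
$a=(a_1,\dots,a_k)$ in $A$. Let $\tau$ be a faithful tracial state.
By~\cite{KP} we may regard $A$ as a unital subalgebra of $\sO_2$, and so of $L$.
Represent $\sO_2$ on the GNS space $K$ of a state extending $\tau$. Then
$L^2(A,\tau)$ is a subspace of $K$ that reduces $A$. For selfadjoint $y\in A$,
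let $y'$ be right multiplication by $y$ on this subspace and zero on its
complement. It commutes with $A$, and tuples satisfy
$\|y'\|_{\oh}\le\|y\|_{\oh}$.

Choose a dense sequence $y^1,y^2,\dots$ in the set of selfadjoint $k$-tuples $y$
in $A$ with $\|y\|_{\oh}\le\epsilon$. Lemma~\ref{lma:deform} gives
representations $\rho_j$ of $\sS$ on $\sF\otimes K$, for $j\ge1$, such that
\[ \rho_j(s_i)=s_i\otimes1+3P\otimes(y^j_i)',\qquad
\|\rho_j-\rho_0\|_{\cb}\le12\epsilon. \]
They commute with $1\otimes A$.

For a \cstar-algebra $C$ of operators and an operator $T$, the distance from
$T$ to $C'$ is half the completely bounded norm of $c\mapsto[T,c]$ on
$C$~\cite{Chr77}. Apply this to $(\rho_0\oplus\rho_j)(\sS)$ and an off-diagonal
matrix unit. It gives an intertwiner within $6\epsilon$ of the identity. The polar
part of this intertwiner is a unitary $U_j$ with
\[ U_j\rho_j(\,\cdot\,)U_j^*=\rho_0,\qquad \|U_j-1\|\le12\epsilon. \]
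On $\bigoplus_j\sF\otimes K$ define
\[ \psi(b)=\bigoplus_jU_j(1\otimes b)U_j^*\quad(b\in A),\qquad
\psi_0(b)=\bigoplus_j1\otimes b\quad(b\in\sO_2). \]
Both representations commute with $\sS\otimes1$, and
$\|\psi-\psi_0|_A\|_{\cb}\le\gamma$. Extend $\psi_0$ to a representation $q$ of
$L$ by sending the generators of $\bF_\infty$ to unitaries that generate
$\psi(A)$. Put
\[ B=\{f\in C([0,1],L): f(0)\in A,\ q(f(1))=\psi(f(0))\}, \]
and identify $A$ with the constant $A$-valued functions.

If $b\in M_m(A)$, then $\psi(b)-q(b)$ has a lift $c\in M_m(L)$ with
$\|c\|\le\gamma\|b\|$. The function $t\mapsto b+tc$ lies in $M_m(B)$. So
$A\subseteq_\gamma B$ completely, in any faithful representation of $C([0,1],L)$.

Suppose that $\theta:A\to B$ is a nonzero $*$-homomorphism. Evaluating at $0$ and
at $1$ gives $*$-homomorphisms $\alpha:A\to A$ and $\beta:A\to L$ with
\[ q\circ\beta=\psi\circ\alpha. \]
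Since $\theta(1)$ is a nonzero continuous path of projections, $p=\alpha(1)$ is
nonzero. Apply Lemma~\ref{lma:lift}, restrict to the $j$-th summand and conjugate
by $U_j^*$. This gives
\[ \Big\|\sum_i(1\otimes\alpha(a_i))\rho_j(s_i)\Big\|\le2. \]
Evaluating in the vector state of $\tau(p)^{-1/2}\,\Omega\otimes\hat p$, we obtain
\[ 3\,\Big|\sum_i\tau(\alpha(a_i)y^j_i)\Big|\le2\tau(p)\qquad\text{for every }j. \]
As $\|\alpha(a)\|_{\oh}\le\epsilon$, the tuple $\alpha(a)$ is in the closure of
the set of the $y^j$. Since $\sum\alpha(a_i)^2=p$, it follows that
$3\tau(p)\le2\tau(p)$. This contradicts the faithfulness of $\tau$.
\end{proof}

The existence of a trace cannot be omitted. The algebra $\sO_2\otimes C^*_r(\bF_2)$
contains $\sO_2$ and embeds in $\sO_2$, so by (HKW) its small near inclusions all give
embeddings.

The algebra $C^*_r(G)$ is nuclear if $G$ is amenable, and has no amenable tracial
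state otherwise~\cite{BO}. So (HKW) and Theorem~\ref{thm:domain} give the
following.

\begin{cor}\label{cor:groups}
A countable exact group $G$ is amenable if and only if there is $\gamma>0$ such
that $C^*_r(G)$ embeds in $B$ whenever a copy $A$ of $C^*_r(G)$ satisfies
$A\subseteq_\gamma B$.
\end{cor}

\section{Exactness and Type I Algebras}

We turn to near inclusions in a given algebra $B$. The coefficients in
Lemma~\ref{lma:deform} will now be sequences of matrices, which become thin only
in the limit.

Fix $0<\gamma<1$ and a $(\gamma/12)$-thin tuple $a=(a_1,\dots,a_k)$ in
$D=C^*_r(\bF_2)$ that lies in the group ring. By Haagerup and
Thorbj{\o}rnsen~\cite{HT}, there are unitary representations
$\lambda_n:\bF_2\to M_{d_n}$ such that $\|\lambda_n(y)\|\to\|y\|_D$ for every $y$
in the group ring. Put $a_i^{(n)}=\lambda_n(a_i)$. These matrices are
selfadjoint and, for every noncommutative polynomial $p$,
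\begin{equation}\label{eq:ht}
\sum_i(a_i^{(n)})^2=1,\qquad \lim_n\|p(a^{(n)})\|=\|p(a)\|.
\end{equation}

\begin{lma}\label{lma:test}
Let $I$ be an ideal of a \cstar-algebra $A$, and let $y_1,\dots,y_k\in A$ be such
that $s_i\mapsto y_i+I$ extends to a $*$-homomorphism $\sS\to A/I$. Suppose
there are completely positive contractions $\pi_n$, from $A$ to \cstar-algebras
containing $\sT\otimes M_{d_n}$, such that
\[ \pi_n(y_i)=s_i\otimes1+3P\otimes a_i^{(n)},\qquad
\lim_n\|\pi_n(z)\|=0\quad(z\in I). \]
Then $A$ is not exact.
\end{lma}

\begin{proof}
Let $W=\prod_nM_{d_n}$, with coordinate maps $\mathrm{ev}_n$. Put
$b_i=(\overline{a_i^{(n)}})_n\in W$ and $y=\sum y_i\otimes b_i$.
If $A$ is exact, then it is locally reflexive by a theorem of Kirchberg, and so
$(A\otimes W)/(I\otimes W)=(A/I)\otimes W$; see \cite[Chapter~9]{BO}.
By~\eqref{eq:two}, $\dist(y,I\otimes W)\le2$. The contractions
$\pi_n\otimes\mathrm{ev}_n$ tend to zero pointwise on $I\otimes W$, so
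\[ \limsup_n\Big\|\sum_i\big(s_i\otimes1+3P\otimes a_i^{(n)}\big)
\otimes\overline{a_i^{(n)}}\Big\|\le2. \]
But the vector state of $\Omega\otimes d_n^{-1/2}\sum_je_j\otimes e_j$ takes the
value $3\operatorname{tr}(\sum_i(a_i^{(n)})^2)=3$ on the $n$-th of these
operators, where $\operatorname{tr}$ is the normalised trace.
\end{proof}

We use two structure theorems. A \cstar-algebra that is not of type~I has a
subalgebra with the CAR algebra as a quotient (Glimm and Sakai; see
\cite[Chapter~6]{Ped}). Every separable unital exact \cstar-algebra is a quotient
of a subalgebra of the CAR algebra (Kirchberg~\cite{Kir95}).

\begin{thm}\label{thm:nonexact}
Let $B\subseteq\sB(H)$ be a \cstar-algebra that is not of type~I, and let
$\gamma>0$. There are separable \cstar-algebras $A_0\subseteq B$ and
$A\subseteq\sB(H)$ such that $A$ is completely $\gamma$-close to $A_0$ and is
not exact.
\end{thm}

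\begin{proof}
We may assume $\gamma<1$. Let $Q$ be the universal UHF algebra, fix a unital copy
of each $M_{d_n}$ in $Q$, and put $C=\sT\otimes Q$. The algebra of convergent
sequences in $C$ is separable, unital and nuclear. By the two theorems just
quoted, it is the image of a separable subalgebra $B_0\subseteq B$ under a
$*$-homomorphism $q$. Let $q_m:B_0\to C$ be the $m$-th coordinate of $q$, let
$q_\infty=\lim_m q_m$, and put $I=\ker q_\infty$. Then $I$ is an ideal of the
\cstar-algebra
\[ E=\{y\in\sB(H): yI\subseteq I,\ Iy\subseteq I\}, \]
and we identify $C$ with $B_0/I\subseteq E/I$. Our aim is to find a tuple in $E/I$
that commutes with $\sT\otimes1$ and is assembled from the matrices $a^{(n)}$.

By a \textsl{lift} of $c\in C$ we mean an element of $B_0$ that $q$ maps to the
constant sequence $c$. Choose a lift $c_0$ of $1$, lifts $c_j$ of
$\ell_j\otimes1$ for $1\le j\le k$, and selfadjoint contractive lifts $b_{n,i}$ of
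$1\otimes a_i^{(n)}$. Enumerate as $p_1,p_2,\dots$ the polynomials in $k$
noncommuting variables that have Gaussian rational coefficients and no constant term.

Let $h$ be a strictly positive element of $I$. By the usual convexity
argument~\cite{Arv}, $I$ has an approximate unit $e_l=f_l(h)$ that is quasicentral
for $B_0$, where each $f_l:[0,\infty)\to[0,1]$ is continuous, vanishes near $0$,
equals $1$ on $[1/l,\infty)$, and satisfies $f_{l+1}f_l=f_l$.

Fix $n$. We claim that if $l$ is sufficiently large and $l'>l$, then the elements
$g=e_{l'}-e_l$ and $x_i=gb_{n,i}g$ satisfy
\begin{enumerate}
\item[(a)] $\|gh\|\le2^{-n}$;
\item[(b)] $\|c_0x_i-x_i\|\le2^{-n}$ and $\|[x_i,c_j]\|\le2^{-n}$, for
$1\le i,j\le k$;
\item[(c)] $\|p_j(x)\|\le2^{-n}+\sup_{0\le t\le1}\|p_j(ta^{(n)})\|$, for $j\le n$.
\end{enumerate}
Indeed, any sequence of such elements $g$, with $l\to\infty$, defines a positive
contraction $\mathbf g$ in $\ell^\infty(B_0)/c_0(B_0)$ that commutes with $B_0$
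and annihilates $I$. Since $h$, $c_0b_{n,i}-b_{n,i}$ and $[b_{n,i},c_j]$ lie in
$I$, the norms in (a) and (b) tend to zero along the sequence. Moreover,
$f\otimes q_\infty(b)\mapsto f(\mathbf g)b$ defines a $*$-homomorphism on
$C_0(0,1]\otimes C$, which carries $t^2\otimes(1\otimes a_i^{(n)})$ to
$\mathbf gb_{n,i}\mathbf g$. So (c) also holds eventually along the sequence.
This proves the claim.

For each $l$ there are $m$ and $l'>l$ with $q_m(e_{l'}-e_l)=1$. To see this, note
that $\|q_m(h)\|\to0$, so that $q_m(e_l)=0$ for some $m$. Since $q_m(I)=C$, the
element $q_m(h)$ is strictly positive in a unital algebra, and so is invertible.
Hence $q_m(e_{l'})=1$ for all large $l'$.

We can therefore choose $l_1<l_1'<l_2<l_2'<\cdots$ and integers $m_n$ so that
\[ g_n=e_{l_n'}-e_{l_n},\qquad x_{n,i}=g_nb_{n,i}g_n \]
satisfy (a), (b) and (c), and $q_{m_n}(g_n)=1$. The $g_n$ are mutually orthogonal.
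So the $m_n$ are distinct, and the sums
\[ \tilde x_i=\sum_nx_{n,i} \]
converge strongly to selfadjoint contractions. By (a), $\tilde x_ih\in I$, and
hence $\tilde x_i\in E$. Let $X_i$ be its image in $E/I$. By (b), $1_CX_i=X_i$ and
$X_i$ commutes with $\sT\otimes1$.

For each $j$, the operator $p_j(\tilde x)$ is the orthogonal sum of the elements
$p_j(x_{n,1},\dots,x_{n,k})$ of $I$. From (c), \eqref{eq:ht} and equicontinuity in
$t$, we get
\[ \|p_j(X)\|\le\limsup_n\sup_{0\le t\le1}\|p_j(ta^{(n)})\|
=\sup_{0\le t\le1}\|p_j(ta)\|. \]
Thus $t\otimes a_i\mapsto X_i$ extends to a $*$-homomorphism on the subalgebra of
$C[0,1]\otimes D$ generated by the $t\otimes a_i$. It follows that
\[ \|X\|_{\oh}\le\|a\|_{\oh}\le\gamma/12. \]

Let $D_1=C^*(1_C,X_1,\dots,X_k)$. Since $\sT$ is nuclear, multiplication gives a
$*$-homomorphism $\Theta:\sT\otimes D_1\to E/I$. The map $\Theta\rho_0$ is the
inclusion of $\sS$ in $C$ as $\sS\otimes1$. By Lemma~\ref{lma:deform},
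\[ \|\Theta\rho_{3X}-\Theta\rho_0\|_{\cb}\le\gamma<1, \]
so $\Theta\rho_{3X}$ is also injective. Let $A_0$ and $A$ be the inverse images in
$E$ of $\Theta\rho_0(\sS)$ and $\Theta\rho_{3X}(\sS)$. They are separable, and
$A_0\subseteq B_0$. Both contain $I$, so distances to them may be computed in
$E/I$, at every matrix level. Hence they are completely $\gamma$-close.

It remains to apply Lemma~\ref{lma:test}. The restriction of $q_{m_n}$ to $I$ maps
onto the unital algebra $C$. It therefore extends uniquely to a $*$-homomorphism
$\pi_n:E\to C$, given by $\pi_n(y)=q_{m_n}(yg_n)$, and $\pi_n$ agrees with
$q_{m_n}$ on $B_0$. We have $\pi_n(\tilde x_i)=1\otimes a_i^{(n)}$. Since
$m_n\to\infty$, we also have $\|\pi_n(z)\|\to0$ for $z\in I$. Choose lifts
$\tilde s_i$ of $s_i\otimes1$ and $\tilde P$ of $P\otimes1$, and put
\[ y_i=\tilde s_i+3\tilde P\tilde x_i. \]
Then $y_i+I=\Theta\rho_{3X}(s_i)$, so $y_i\in A$, and
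$\pi_n(y_i)=s_i\otimes1+3P\otimes a_i^{(n)}$. By the lemma, $A$ is not exact.
\end{proof}

Subalgebras of exact algebras are exact. Taking $B$ to be the CAR algebra, we
obtain the following.

\begin{cor}
For every $\gamma>0$ there are completely $\gamma$-close separable
\cstar-algebras of which one is exact and the other is not.
\end{cor}

The main theorem now follows. It settles the embedding problem for every exact,
and in particular every nuclear, algebra $B$.

\begin{thm}\label{thm:main}
For an exact \cstar-algebra $B\subseteq\sB(H)$, the following conditions are
equivalent:
\begin{enumerate}
\item $B$ is of type~I.
\item There is $\gamma>0$ such that every separable \cstar-algebra
$A\subseteq\sB(H)$ with $A\subseteq_\gamma B$ embeds in $B$.
\item There is $\gamma>0$ such that every separable \cstar-algebra
$A\subseteq\sB(H)$ with $A\subseteq_\gamma B$ completely is exact.
\end{enumerate}
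When they hold, $\gamma$ may be taken to be the constant $\gamma_0$ of
\textup{(HKW)}.
\end{thm}

\begin{proof}
Condition~(2) implies~(3) because $B$ is exact, and (3) implies~(1) by
Theorem~\ref{thm:nonexact}. Assume~(1), and let $A\subseteq_{\gamma_0}B$ with $A$
separable. Algebras of type~I are nuclear, so by (HKW) it is enough to show that
$A$ is of type~I.

Suppose not. Then some subalgebra $A_1\subseteq A$ maps onto the CAR algebra. The
mapping telescope of the system $M_2\subseteq M_4\subseteq\cdots$ is nuclear and
also maps onto the CAR algebra. It is projective, by a theorem of Loring and
Pedersen~\cite{LP}, so this surjection lifts to a $*$-homomorphism into $A_1$.
The image $A_2$ of the lift is separable and nuclear. It is not of type~I, since it has the CAR algebra
as a quotient. But $A_2\subseteq_{\gamma_0}B$, so $A_2$ embeds in $B$ by (HKW). This is
impossible, since subalgebras of type~I algebras are of type~I.
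\end{proof}

We close with an example that needs no lifting arguments. On
$H=\bigoplus_n\sF\otimes\bC^{d_n}$ consider the $k$ selfadjoint operators
\[ y_i=\bigoplus_n\big(s_i\otimes1+3P\otimes a_i^{(n)}\big), \]
and put
\[ A=C^*(1,y_1,\dots,y_k)+\sK(H),\qquad A_0=\sS\otimes1+\sK(H),\qquad
B=\sT\otimes1+\sK(H). \]
By~\eqref{eq:ht} and the nuclearity of $\sT$, there is a natural $*$-homomorphism
\[ \sT\otimes D\to\prod_n(\sT\otimes M_{d_n})\Big/\bigoplus_n(\sT\otimes M_{d_n}). \]
For a polynomial $f$ with matrix coefficients, each direct summand of
$f(y)-f(s)\otimes1$ has finite rank. So~\eqref{eq:close} shows that this
difference has essential norm at most $\gamma\|f(s)\|$. Hence $A$ and $A_0$ are
completely $\gamma$-close extensions of $\sS$ by the compact operators. The
second is split and lies in the nuclear algebra $B$. The first is not exact, by
Lemma~\ref{lma:test} with $\pi_n$ the compression to the $n$-th summand. Thus
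$A\subseteq_\gamma B$, while $A$ embeds in no nuclear \cstar-algebra.

\end{document}
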